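\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bT}{\overline\Theta}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The pressure equation at arbitrary disorder]{The stochastic pressure equation with log-correlated Gaussian coefficients at arbitrary disorder}
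\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
\[
-\nabla\cdot(e^{\beta Z_\eps}\nabla U_\eps)=\nabla\cdot(e^{\beta Z_\eps}\mathbf F)
\]
on the torus $\T^d$, where $Z_\eps$ is a mollified log-correlated Gaussian field, $\mathbf F$ is a constant vector, and the products are ordinary ones. For every $d\ge2$ and every $\beta>0$ we prove that $U_\eps$ converges uniformly, in probability, to a H\"older continuous limit that does not depend on the radial mollifier. Solutions of Dirichlet problems converge as well. After division by a deterministic factor, the energies converge to a nondegenerate local energy form. The main step is a non-perturbative comparison of capacities with Poincar\'e constants, uniform in $\eps$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The steady pressure in a porous medium of permeability $a$ solves $\nabla\cdot(a\nabla P)=0$. We are interested in $a=e^{\beta Z}$, where $\beta>0$ and $Z$ is a centered Gaussian field on $\T^d$ whose covariance is smooth off the diagonal and has the form
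\begin{equation}\label{e.cov}
\E[Z(x)Z(y)]=\log\frac1{|x-y|}+g(x,y),\qquad g\in C^\infty,
\end{equation}
near it. Such a field is only a distribution. We therefore fix a nonnegative radial $\rho\in C_c^\infty(B_{1/2})$ of integral one, and set $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$ and $Z_\eps=\rho_\eps*Z$. Imposing a mean gradient $\mathbf F\in\R^d$ and writing $P=\mathbf F\cdot x+U_\eps$, we arrive at
\begin{equation}\label{e.main}
-\nabla\cdot(e^{\beta Z_\eps}\nabla U_\eps)=\nabla\cdot(e^{\beta Z_\eps}\mathbf F)\quad\text{in }\T^d,\qquad\int_{\T^d}U_\eps=0.
\end{equation}
The question is what happens as $\eps\to0$.

Avelin, Kuusi, Nummi, Saksman, T\"olle and Viitasaari treated the case $d=1$, where there are explicit formulas \cite{A1}. For $d\ge2$ and $\beta<\sqrt d$ they solved a version of the equation in which the products are Wick products \cite{A2}. They left open the limits of regularizations and the Dirichlet problem. For the planar lattice free field, Biskup, Ding and Goswami proved subpolynomial bounds on effective resistances at every temperature \cite{BDG}.

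The closest earlier result is due to Armstrong, Bou-Rabee and Kuusi \cite{ABK}. They construct the limiting Dirichlet form and diffusion in every dimension when the disorder is \emph{sufficiently small}. Their induction shows that the operator stays close to a multiple of the Laplacian at each scale, which cannot be expected for large $\beta$. Our result needs no restriction on $\beta$.

\begin{theorem}\label{t.intro}
Let $d\ge2$ and $\beta>0$. The solution of \eqref{e.main} converges in probability in $C(\T^d)$ to a H\"older continuous function that is determined by $Z$ and does not depend on $\rho$. There are deterministic numbers $\bar c_\eps$, regularly varying in $\eps$, such that
\[
\bar c_\eps^{-1}\int_{\T^d}e^{\beta Z_\eps}|\mathbf F+\nabla U_\eps|^2\longrightarrow\mathbf F\cdot\mathbf A\mathbf F
\]
in probability, where the random matrix $\mathbf A$ is almost surely positive definite.
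\end{theorem}

Theorem~\ref{t.main} adds the convergence of the energy forms and of Dirichlet problems. Both statements cover $\beta\ge\sqrt{2d}$, where $e^{\beta Z_\eps}/\E e^{\beta Z_\eps}$ tends to zero. We do not obtain a rate of convergence or the index of $\bar c_\eps$. Unlike \cite{ABK}, we use Gaussianity and rotation invariance, and we treat only the elliptic problem.

The proof compares the capacity of an annulus with the constant in a Poincar\'e inequality. Their product $\Theta$ acts as an ellipticity ratio, and we show that it cannot reach a large record value. If it did, a nearly extremal function for the Poincar\'e inequality would be almost constant along the streamlines of the capacitary flux. This would remain true after resampling many coarse layers of the field. An entropy bound shows that the resampled streamlines through a common point spread out enough to meet thick points of the original field. A hypercontractive variance bound then allows us to average over the fine layers, and hence over rotations. After this averaging the streamlines join any two regions, so the function is almost constant, a contradiction.

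Several ideas are borrowed. Comparing resistance and Poincar\'e constants goes back to Kusuoka and Zhou \cite{KZ}, and $\Theta$ is a relative of the coarse-grained contrast of \cite{AK,AADKM}. Lemma~\ref{l.blend} is a form of the Whitney blending of Eriksson-Bique \cite{EB}. The variance bound is Talagrand's \cite{Ta}; see also \cite{Ch}. Uniqueness follows the outline of Gwynne and Miller \cite{GM}, also used in \cite{ABK}: two limits are shown to be comparable, and then the optimal constants are shown to agree.

\subsection{Relation to the physical model}
In \cite{A2} the coefficient $e^{\beta Z}$ models the permeability of crustal rock in a geothermal reservoir, with $d=3$. Darcy's law involves the ordinary product of permeability and pressure gradient, and the model gives no reason for $\beta$ to be small. Our results say that the pressure field is insensitive to the microscopic cutoff. In the effective permeability $\bar c_\eps\mathbf A$, and in the flow rate between wells held at fixed pressures, the cutoff survives only through the factor $\bar c_\eps$.

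\subsection{Notation}
A large integer $b$ is fixed in Section~\ref{s.basic}. The cubes $b^{-k}(z+[0,1]^d)$, $z\in\Z^d$, form the \emph{generation} $\cD_k$. The center of $Q$ is $z_Q$, and $Q_0=[0,1]^d$. Multiples of cubes and balls are concentric. We put
\[
r_k=b^{1-k},\qquad A(x,k)=\{y:r_k<|y-x|<9r_k\}.
\]
The norm of $L^m(\P)$ is $\|\cdot\|_m$. Constants $c,C$ never depend on $\eps\in(0,1]$.

\subsection{The plan}
Section~\ref{s.prelim} introduces the field and the class of limiting forms. Section~\ref{s.main} proves the main result from uniform regularity estimates, which are established in Section~\ref{s.reg}. Three Gaussian estimates are collected in the appendix.

\section{Log-correlated fields and energy forms}\label{s.prelim}

\subsection{Basic facts on log-correlated fields}
Let $\xi$ be white noise on $\R^d\times(0,\infty)$. Let $\varphi\in C_c^\infty(B_{1/2})$ be nonnegative and radial with $\int\varphi^2=1$, and write $\varphi_t=e^{dt/2}\varphi(e^t\cdot)$. Set
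\[
X^s(x)=\int_0^s\!\!\int\varphi_t(x-y)\,\xi(dy\,dt),\qquad X=X^\infty,\qquad X_k=X^{k\log b}.
\]
The law of $X$ is invariant under isometries, and its covariance has the form \eqref{e.cov}. By \cite[Theorem A]{JSW}, two centered Gaussian fields whose locally integrable covariances differ by a kernel in $H^{s}_{\rm loc}$, $s>d$, can be coupled on a relatively compact subdomain so that they differ by a H\"older continuous function. We therefore work mostly with
\[
a=a_\eps=\exp(\beta\rho_\eps*X).
\]

The increment $X^{t}-X^s$ has variance $t-s$ and range of dependence $e^{-s}$. The supremum of $e^{-t}|\nabla(X^t-X^s)|$ over a ball of radius $e^{-t}$ has Gaussian tails, uniformly in $s<t$.

At generation $k$, the noise with $t\le k\log b$ is called \emph{coarse} and the rest \emph{fine}. Let $N=\lfloor\log_b(1/\eps)\rfloor$. For $k\le N$ we have
\begin{equation}\label{e.scale}
a=e^{\beta\rho_\eps*X_k}a^{(k)},\qquad a^{(k)}(b^{-k}\cdot)\overset{\rm law}=a_{b^k\eps},
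\end{equation}
where $a^{(k)}(x)$ depends only on the fine noise within distance $b^{-k}$ of $x$.

\begin{lemma}\label{l.scales}
There are $q>0$ and $M<\infty$ with the following property. For $1\le k\le K$, let $E_k$ be an event of probability at most $q$, determined by the noise within distance $b^{-k}$ of $A(x,k)$. Outside an event of probability $b^{-10dK}$, for all but $K/100$ of these $k$, the event $E_k$ fails and $r_k|\nabla X_k|\le M$ on $B_{10r_k}(x)$.
\end{lemma}

\begin{proof}
The events $E_k$ are independent. So are the variables $G_i=r_i\sup_{B_{10r_i}(x)}|\nabla(X_i-X_{i-1})|$, which have uniform Gaussian tails. Moreover $\sum_{k\le K}r_k\sup_{B_{10r_k}(x)}|\nabla X_k|\le2\sum_{i\le K}G_i$. Apply Chernoff's bound to $\sum\one_{E_k}$ and to $\sum G_i$.
\end{proof}

\subsection{Energy forms and their limits}

\begin{definition}
An \emph{energy form} is a lower semicontinuous quadratic functional $\cE:C_0(\R^d)\to[0,\infty]$ with dense domain $\cF$, together with a symmetric bilinear map $\Gamma$ from $\cF\times\cF$ to finite signed measures. We require that $\Gamma(u)=\Gamma(u,u)$ is nonnegative with mass $\cE(u)$. We also require the chain rule: if $u=(u_1,\dots,u_m)\in\cF^m$, $\Phi\in C^1$ and $\Phi(0)=0$, then $\Phi(u)\in\cF$ and
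\[
\Gamma(\Phi(u),v)=\textstyle\sum_i\partial_i\Phi(u)\,\Gamma(u_i,v).
\]
A function $u$ is \emph{harmonic} in an open set $U$ if it agrees locally in $U$ with elements of $\cF$, and $\int d\Gamma(u,w)=0$ for all $w\in\cF$ with compact support in $U$.
\end{definition}

The chain rule provides cutoff functions in $\cF$, and shows that the restriction of $\Gamma(u)$ to an open set depends only on the restriction of $u$. We write $e^f\cE$ for the form with energy measures $e^f\Gamma$.

We use $\Gamma$-convergence with respect to the uniform norm \cite{DM}. Thus $\cE_n\to\cE$ means that $\liminf\cE_n(u_n)\ge\cE(u)$ whenever $u_n\to u$, and that each $u$ has a \emph{recovery sequence}, along which the energies converge to $\cE(u)$.

\begin{lemma}\label{l.gamma}
Let $\cE_n$ be energy forms that $\Gamma$-converge to a functional $\cE$ with dense domain.
\begin{enumerate}
\item[(a)] $\cE$ is an energy form, and $\Gamma(v)$ does not charge the level sets of $v$.
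\item[(b)] If $f_n\to f$ in $C_0$, then $e^{f_n}\cE_n\to e^f\cE$.
\item[(c)] Suppose that $u_n\to u$ uniformly in $U$, that $\Gamma_n(u_n)(U)$ is bounded, and that $\cE_n(u_n,w_n)\to0$ for all $w_n$ of bounded energy compactly supported in $U$. Then $u$ is harmonic in $U$, and $\Gamma_n(u_n)\to\Gamma(u)$ vaguely in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The limit is quadratic and lower semicontinuous \cite{DM}. Call $(w_n)$ null if $w_n\to0$ with bounded energy. Expanding $\cE_n(v_n+tw_n)$ shows that a sequence $v_n\to v$ of bounded energy is a recovery sequence exactly when $\cE_n(v_n,w_n)\to0$ for all null $(w_n)$. In that case $\cE_n(v_n,u_n)\to\cE(v,u)$ whenever $u_n\to u$ with bounded energy.

For recovery sequences $(v_n),(\chi_n)$ and null $(w_n)$,
\begin{equation}\label{e.divcurl}
\int\chi_n\,d\Gamma_n(v_n,w_n)=\cE_n(v_n,\chi_nw_n)-\int w_n\,d\Gamma_n(v_n,\chi_n)\to0 .
\end{equation}
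By density, $\int f\,d\Gamma_n(v_n,w_n)\to0$ for all $f\in C_0+\R$. Hence $C^1$ functions of recovery sequences are recovery sequences. Consequently $2\int\chi_n\,d\Gamma_n(v_n)=2\cE_n(v_n,\chi_nv_n)-\cE_n(v_n^2,\chi_n)$ converges. So $\Gamma_n(v_n)$ converges weakly on $\R^d\cup\{\infty\}$ to a measure $\Gamma(v)$, which inherits the chain rule.

Compose $v$ with functions $\Phi$ that are flat near a given level, satisfy $0\le\Phi'\le1$, and tend to the identity. Lower semicontinuity shows that $\Gamma(v)$ gives no mass to that level set. In particular it gives none to $\infty$. This proves (a). Part (b) follows by expanding $\int e^{f_n}d\Gamma_n(v_n+w_n)$.

For (c), multiply by recovery cutoffs and shrink $U$, so that $u_n\to u$ in $C_0$ with bounded energy. Testing with recovery sequences supported in $U$ shows that $u$ is harmonic. Let $(v_n)$ recover $u$ and put $w_n=u_n-v_n$. If $\chi_n$ is supported in $U$, then \eqref{e.divcurl} also holds with $u_n$ in place of $v_n$. Subtracting gives $\int\chi_n\,d\Gamma_n(w_n)\to0$.
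\end{proof}

A \emph{condenser} $\bp$ consists of finitely many disjoint \emph{plates}, each a union of cubes of one generation, with a rational value attached to each. One plate has bounded complement and value $0$, and some value is nonzero. We write $\cE[\bp]$ for the least energy of a function taking these values on the plates. A minimizer is called a \emph{potential}.

\begin{lemma}\label{l.cond}
Let $\cE_n$ be energy forms for which every condenser has a potential obeying the maximum principle off the plates. If $\cE_n[\bp]$ converges for every $\bp$, then $\cE_n$ has the $\Gamma$-limit
\begin{equation}\label{e.cond}
\cE(f)=\lim_{\eta\to0}\lim_{n\to\infty}\cE_n[\bp_{f,\eta}],\qquad f\ne0,
\end{equation}
where the condensers $\bp_{f,\eta}$ depend only on $f$ and on the rational number $\eta$.
\end{lemma}

\begin{proof}
Give the value $i\eta$ to a plate lying between $\{|f-i\eta|\le\eta^2\}$ and $\{|f-i\eta|\le2\eta^2\}$. There is a $\Phi$ with $0\le\Phi'\le1+C\eta$ that equals $i\eta$ within distance $3\eta^2$ of each $i\eta$. If $f_n\to f$, then $\Phi(f_n)$ is eventually admissible, which gives the lower bound. The potentials are within $\eta$ of $f$ by the maximum principle, which gives a recovery sequence.
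\end{proof}

\section{Main result}\label{s.main}

Let $\bar c_\eps$ be the expectation of the least value of $\int a_\eps|\nabla u|^2$ among functions equal to $1$ on $Q_0$ and to $0$ outside $3Q_0$. We say that random forms \emph{converge in probability} if every sequence has a subsequence along which they almost surely $\Gamma$-converge to the stated limit.

\begin{theorem}\label{t.main}
Let $d\ge2$ and $\beta>0$. There is a random energy form $\cE$, determined by $X$ and independent of $\rho$, with the following properties.
\begin{enumerate}
\item[(a)] The forms $\bar c_\eps^{-1}\int a_\eps|\nabla u|^2$ converge to $\cE$ in probability. Their condenser energies converge to $\cE[\bp]\in(0,\infty)$.
\item[(b)] Almost surely, if $\Gamma(u)$ vanishes on a connected open set, then $u$ is constant there.
\item[(c)] Let $\Omega$ be a bounded open set with a uniform exterior cone condition, and let $f\in C(\partial\Omega)$. The solution of $\nabla\cdot(a_\eps\nabla u_\eps)=0$ in $\Omega$ with boundary values $f$ converges in probability in $C(\overline\Omega)$. The limit is the unique $\cE$-harmonic function with these boundary values, and it is locally H\"older continuous.
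\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{t.main} and~\ref{t.intro}]
We use Theorem~\ref{t.reg} below, and its normalization $\cE_\eps=c(\eps)^{-1}\int a_\eps|\nabla\cdot|^2$.

\smallskip\noindent\emph{Step 1. Compactness.}
The variables $G_\eps=\log\cE_\eps[\bp]$ are tight by Theorem~\ref{t.reg}(i). The differential of $G_\eps$ with respect to $\log a$ is the normalized energy measure of the potential. By Theorem~\ref{t.reg}(iv) and Lemma~\ref{l.var}, $G_\eps$ is within $Cb^{-ck}$ in $L^2(\P)$ of its conditional expectation given the coarse noise of generation $k$. This expectation is a $\beta$-Lipschitz function of $X_k$ in the uniform norm on a fixed ball. By Arzel\`a--Ascoli, $(G_\eps)$ is precompact in probability.

Take $\eps_n\to0$ along which all condenser energies converge almost surely. Lemma~\ref{l.cond} gives a $\Gamma$-limit $\cE$. A tight sequence has an almost surely finite lower limit. Hence by Theorem~\ref{t.reg}(iii) the potentials have uniform limit points, and the domain of $\cE$ is dense. So $\cE$ is an energy form. It satisfies (b) by Theorem~\ref{t.reg}(i). Composing recovery sequences with functions flat near the plate values shows that $\cE[\bp]=\lim\cE_{\eps_n}[\bp]$. By (b), the potentials of $\cE$ are unique.

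Let $\mathcal L$ be the set of all such limits, for two fixed mollifiers. It is compact for convergence in probability of the condenser energies. Each $\cE\in\mathcal L$ is a function of $\xi$, and inherits the following properties from $\cE_{\eps_n}$.
\begin{itemize}
\item It is covariant under isometries.
\item Its energy measures in an open set depend only on the nearby noise.
\item If a compactly supported shift of $\xi$ adds $f$ to $X$, it changes $\cE$ into $e^{\beta f}\cE$.
\end{itemize}
The functions $f$ arising in this way are dense in $C_0$. By the Cameron--Martin theorem, an almost sure inequality $\cE'\le C\cE$ between two limits, with $C$ deterministic, therefore implies $\Gamma'\le C\Gamma$.

\smallskip\noindent\emph{Step 2. Regular scales.}
Let $\cE,\cE'\in\mathcal L$. Passing to a subsequence, assume that $\cE_{b^k\eps_n}\to\cE^{[k]}\in\mathcal L$ and $c(b^k\eps_n)/c(\eps_n)\to\varrho_k\in(0,\infty)$ for each $k$. By \eqref{e.scale}, $\Gamma$ is the product of
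\[
\sigma_k=\varrho_kb^{-(d-2)k}e^{\beta X_k}
\]
and the rescaled energy measure of $\cE^{[k]}$, evaluated at the fine noise. The same holds for $\cE'$, with $\sigma_k'=t_k\sigma_k$ for a deterministic $t_k$.

Let $u$ be an $\cE$-potential, and write $r=r_k$. Call $(x,k)$ \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] We have $r|\nabla X_k|\le M$ on $B_{10r}(x)$. There are cutoffs for $B_r(x)\subset B_{4r}(x)$ with $\cE$-energy at most $M\sigma_k(x)$, and with $\cE'$-energy at most $Mt_k\sigma_k(x)$.
\item[(R2)] We have $\sigma_k(x)(\osc_{B_{6r}(x)}u)^2\le M\,\Gamma(u)(B_{10r}(x))$. If $B_{10r}(x)$ misses the plates, this also holds with the oscillation replaced by $r^\gamma$ times the $C^\gamma$ seminorm on $\{4r<|y-x|<6r\}$.
\end{itemize}
To verify (R2), apply Theorem~\ref{t.reg}(ii) to $a^{(k)}$ in subannuli of $A(x,k)$, and use the maximum principle. If a plate with value $c$ meets $B_{7r}(x)$, then for large $k$ it contains a ball of radius comparable to $r$ in the annulus, and we use the subsolution $|u-c|$.

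The lower limits in $n$ of the best constants in these estimates are local, and tight uniformly in $k$. So are the normalized cutoff energies. Lemma~\ref{l.scales} and Borel--Cantelli now give a deterministic $M$ such that almost surely, for large $K$, each $x\in b^{-K}\Z^d$ in a given bounded set has at most $K/50$ irregular $k\le K$.

We also need a counting fact. Suppose a finite measure satisfies $\nu(B_r(x))\ge r^{d+1}$ for all small $r$. Multiplying the ratios below shows that, for large $K$, all but $K/50$ of the $k\le K$ satisfy
\begin{equation}\label{e.doubling}
\nu(B_{r_{k-1}}(x))\le C\nu(B_{r_{k+1}}(x)),
\end{equation}
where $C$ depends only on $b$ and $d$.

\smallskip\noindent\emph{Step 3. The two limits are comparable.}
Let $D$ be a closed ball containing a neighborhood of the support of $u$, and let $\nu=\Gamma(u)+\eta\one_{2D}\,dx$. Let $t(K)$ be a median of the $t_k$ with $K/2\le k\le K$. For $x\in D$ let $x'$ be the nearest point of $b^{-K}\Z^d$. For large $K$, each $x$ has a $k\in[K/2,K]$ such that $(x',k)$ is regular, \eqref{e.doubling} holds, and $t_k\le t(K)$.

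Choose finitely many disjoint balls $B_{r_{k_i+1}}(x_i)$ of this kind whose triples cover $D$. Let $D_i=B_{4r_{k_i}}(x_i')$, and let $\chi_i$ be the $\cE'$-cutoffs from (R1). Define
\[
\hat u(y)=\max_{i:\,y\in D_i}\Big(\inf_{D_i}u+\chi_i(y)\osc_{D_i}u\Big)
\]
on $D$, and $\hat u=0$ elsewhere. At each point of $D$ some $\chi_i$ equals $1$, and its term is at least $u$. Near $\partial D_i$ the $i$th term is at most $u$. Thus $\hat u$ is locally a maximum of finitely many functions of finite energy. Forming the same maximum with recovery sequences, and using (R1), (R2) and \eqref{e.doubling}, gives
\[
\cE'(\hat u)\le\sum_i(\osc_{D_i}u)^2\cE'(\chi_i)\le Ct(K)\,\nu(\R^d).
\]
As $K\to\infty$, $\hat u\to u$ uniformly. Let $t\in[0,\infty]$ be a limit point of $t(K)$. Letting $\eta\to0$ we get $\cE'[\bp]\le Ct\,\cE[\bp]$, and by symmetry $\cE[\bp]\le Ct^{-1}\cE'[\bp]$. Hence $0<t<\infty$. By \eqref{e.cond} and Step 1, there are optimal deterministic constants $0<c_*\le C_*<\infty$ with
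\begin{equation}\label{e.bilip}
c_*\Gamma\le\Gamma'\le C_*\Gamma .
\end{equation}
The same bounds hold for the pairs $(\cE^{[k]},t_k\cE'^{[k]})$. In particular $t_k\asymp1$.

\smallskip\noindent\emph{Step 4. The optimal constants are attained after a blow-up.}
Let $\delta>0$. By \eqref{e.cond} and optimality, some potential $u$ satisfies $\cE'(u)>(C_*-\delta)\cE(u)$ with positive probability. On this event there is a point $x$ off the plates such that, for all small $r$,
\[
(C_*\Gamma-\Gamma')(u)(B_r(x))\le\delta\,\Gamma(u)(B_r(x)),\qquad\Gamma(u)(B_r(x))\ge r^{d+1}.
\]
Here we used Lemma~\ref{l.gamma}(a) and differentiation of measures. Caccioppoli's inequality and (R1) give $\Gamma(u)(B_{r_k}(x'))\le4M\sigma_k(x')(\osc_{B_{4r_k}(x')}u)^2$.

Take a large $k$ such that $(x',k)$ is regular and \eqref{e.doubling} holds for $\Gamma(u)$. Rescale $u$ about $x'$ by $b^k$, subtract a constant, and divide by its oscillation on $\partial B_{5b}$. With $A'=\{4b<|y|<6b\}$, we see that the following event $E_k$ occurs for the rescaled fine noise. There are functions $v,f$ on $A'$ such that $v$ is harmonic for $e^f\cE^{[k]}$, and
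\begin{gather*}
\|f\|_{C^1(A')}+\|v\|_{C^\gamma(A')}+\Gamma^{[k]}(v)(A')\le C,\qquad\osc_{\partial B_{5b}}v=1,\\
(C_*\Gamma^{[k]}-t_k\Gamma'^{[k]})(v)(A')\le C\delta .
\end{gather*}
This event is local. It is analytic and hence measurable, as are the similar events below. At $x'$ it occurs for at least $90$ percent of the $k\le K$. By Lemma~\ref{l.scales} and Borel--Cantelli, $\P(E_k)>q$ for at least $80$ percent of the $k\le K$, once $K$ is large.

The same is true with $\cE$ and $\cE'$ exchanged. Choose $k_n$ for which both conclusions hold with $\delta=1/n$. Along a subsequence, $(\cE^{[k_n]},t_{k_n}\cE'^{[k_n]})$ converges almost surely to a pair $(\hat\cE,\hat\cE')$ of multiples of elements of $\mathcal L$, which satisfies \eqref{e.bilip}.

With probability at least $q$, infinitely many $E_{k_n}$ occur, and we can extract uniform limits $v,f$. The Cauchy--Schwarz inequality for the nonnegative form $C_*\Gamma^{[k]}-t_k\Gamma'^{[k]}$ shows that Lemma~\ref{l.gamma}(c) applies to both sequences of forms, weighted by $e^{f_n}$. Thus, with positive probability, there is a nonconstant $v$ such that
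\begin{equation}\label{e.top}
v\text{ is }e^f\hat\cE\text{-harmonic and }\hat\Gamma'(v)=C_*\hat\Gamma(v)\text{ in }A'.
\end{equation}
Likewise, with positive probability, some $g$ that is nonconstant on $\partial B_{5b}$ satisfies $\hat\Gamma'(g)=c_*\hat\Gamma(g)$ in $A'$.

\smallskip\noindent\emph{Step 5. The optimal constants agree.}
For a ball $B$ let $\mathcal N(B)$ be the set of $g$ in the domain with $\hat\Gamma'(g)=c_*\hat\Gamma(g)$ in $B$. It is the null space of a nonnegative form obeying the chain rule, so it is an algebra. It is unchanged by compactly supported shifts of $\xi$. Events defined through it therefore have probability $0$ or $1$.

Fix $s\in(0,1)$. Two points of $\partial B_{5b}$ can be joined near this sphere by steps of length exactly $s$. So there are deterministic $x,y$ with $|x-y|=s$, and neighborhoods of them, whose images under some $g\in\mathcal N(B_1(x))$ are disjoint with positive probability. This then holds almost surely, and by isometry covariance it holds for every pair at distance $s$. Cover the pairs of distinct points by countably many such products of neighborhoods. Stone--Weierstrass shows that, almost surely, $\mathcal N(B)$ is dense in $C(\overline B)$ for every rational ball of radius less than $1/2$.

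Suppose $c_*<C_*$. Take $v$ as in \eqref{e.top} and such a ball $B\subset A'$. For $g\in\mathcal N(B)$, Cauchy--Schwarz gives $C_*\hat\Gamma(v,g)=\hat\Gamma'(v,g)=c_*\hat\Gamma(v,g)$ in $B$. Hence $\hat\Gamma(v,g)=0$ there. For $\phi$ in the domain with compact support in $B$,
\[
0=\int e^f\,d\hat\Gamma(v,g\phi)=\int ge^f\,d\hat\Gamma(v,\phi).
\]
By density $\hat\Gamma(v,\phi)=0$. So $\hat\Gamma(v)=0$ in $A'$, contradicting (b). We conclude that any two elements of $\mathcal L$ differ by a deterministic factor.

\smallskip\noindent\emph{Step 6. Concluding the proof.}
Condenser energies are uniformly integrable, so the normalization $\bar c_\eps$ fixes this factor. This proves (a) and (b). Compare $\eps$ and $e^s\eps$ by \eqref{e.scale}, with $e^s$ in place of $b^k$. Both normalized forms have nondegenerate limits, so $\bar c_{e^s\eps}/\bar c_\eps$ has a positive limit. Thus $\bar c_\eps$ is regularly varying.

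In (c), Theorem~\ref{t.reg} gives equicontinuity and the H\"older bound, and Caccioppoli's inequality bounds the local energies. By Lemma~\ref{l.gamma}(c), limit points are harmonic. If $u,u'$ are harmonic with the same boundary values, test their difference with $\Phi(u-u')$, where $\Phi$ is nondecreasing and vanishes near $0$. This function has zero energy, so $u=u'$ by (b).

On the torus, cover by finitely many small balls in each of which $Z=X+Y$, for a copy of $X$ and a continuous $Y$. By (a) and Lemma~\ref{l.gamma}(b) the normalized forms converge in each ball, and the limits agree on overlaps. Lift to $\R^d$, and take a periodic partition of unity $(\chi_i)$ with tight energies, subordinate to small balls with centers $x_i$. The competitor $\sum\chi_i\,\mathbf F\cdot x_i$ shows that $P_\eps=\mathbf F\cdot x+U_\eps$ has tight energy in a period cell.

Theorem~\ref{t.reg}(ii) now gives tight oscillation and H\"older bounds. By Lemma~\ref{l.gamma}(c), limit points are harmonic and the energies converge. The difference of two limit points is periodic and harmonic with mean zero, so it vanishes. For $\mathbf F\ne0$ the limit of $P_\eps$ is nonconstant, so its energy is positive.
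\end{proof}

\section{Regularity of solutions of the mollified PDE}\label{s.reg}

In the next statement, $V_\eps\ge1$ denotes a tight family of random variables and $\gamma>0$ a constant. Both may depend on the data of each part.

\begin{theorem}\label{t.reg}
There are numbers $c(\eps)>0$ with $c(\eps)\asymp c(b\eps)$ such that $\cE_\eps(u;U)=c(\eps)^{-1}\int_Ua_\eps|\nabla u|^2$ has the following properties.
\begin{enumerate}
\item[(i)] Each $\cE_\eps[\bp]$ is bounded in $L^2(\P)$. Given two balls in a connected open set $U$, we have $\cE_\eps(u;U)\ge1/V_\eps$ whenever $u\le0$ on one and $u\ge1$ on the other.
\item[(ii)] Fix a bounded connected open set $U$, a set $U'\Subset U$, and $\delta,M>0$. Let $M^{-1}\le\hat a/a_\eps\le M$. Let $v$ be a solution of $\nabla\cdot(\hat a\nabla v)=0$ in $U$, or a nonnegative subsolution vanishing on a ball of radius $\delta$ in $U'$. Then
\[
\osc_{U'}v\le V_\eps\,\cE_\eps(v;U)^{1/2},\qquad\osc_{U'}v\le(1-1/V_\eps)\osc_Uv.
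\]
Solutions also satisfy $|v(x)-v(y)|\le V_\eps(|x-y|+\eps)^\gamma\osc_Uv$ in $U'$.
\item[(iii)] For a Dirichlet problem as in Theorem~\ref{t.main}(c), there is a modulus of continuity $\mathfrak m$ with $|u_\eps(x)-u_\eps(y)|\le V_\eps\,\mathfrak m(|x-y|+\eps)$ in $\overline\Omega$.
\item[(iv)] The energy measure $\mu_\eps$ of a condenser potential, normalized to have mass one, satisfies $\E\sup_x\mu_\eps(B_r(x))\le Cr^\gamma$ for $r\ge\eps$.
\end{enumerate}
\end{theorem}

For the rest of this section we write $\cE=\cE_\eps$.

\subsection{Capacities and Poincar\'e inequalities}\label{s.basic}
Put
\[
p=100d,\qquad\alpha=\min\{\beta,\sqrt{2(d-1)}\},\qquad\lambda=\alpha\beta-\alpha^2/2,
\]
and let $n_0=\lceil2p\beta/\alpha\rceil$ and $R=100dn_0$. We fix $b\ge10^4R$ large enough for Lemmas~\ref{l.poincare} and~\ref{l.partition}.

For $Q\in\cD_k$ let $Q^*=B_{10Rb^{-k}}(z_Q)$. Let $\psi_Q$ minimize the energy among functions equal to $1$ on $B_{\sqrt d\,b^{-k}}(z_Q)$ and to $0$ outside $B_{Rb^{-k}}(z_Q)$. Put $\Cp(Q)=\cE(\psi_Q)$. We define $c(\eps)$ by the condition $\|\Cp(Q_0)\|_p=1$.

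Averages are taken with respect to probability measures $m_Q$ that favor high permeability. If $k\ge N$, then $m_Q$ is normalized Lebesgue measure on $Q$. If $k<N$, we sum over the children of $Q$ and set
\[
m_Q=Z_Q^{-1}\sum_{Q'}e^{\beta(X_{k+1}-X_k)(z_{Q'})}m_{Q'},
\]
where $Z_Q$ normalizes the mass. Write $m_Qu=\int u\,dm_Q$. Let $\Res(Q)$ be the least constant such that
\[
|m_{Q'}u-m_{Q''}u|^2\le\Res(Q)\,\cE(u;Q^*)
\]
for all $u$ and all $Q',Q''\in\cD_{k+1}$ in $3Q$. By convexity the inequality also holds when one or both cubes belong to $\cD_k$. The \emph{contrast} and its running maximum are
\[
\Theta(\eps)=\|\Res(Q_0)\|_p,\qquad\bT=1\vee\sup_{\eps\le\eps'\le1}\Theta(\eps')<\infty .
\]

For $k\le N$ and $Q\in\cD_k$ put $c_k=c(b^k\eps)$, $\Theta_k=\Theta(b^k\eps)$ and
\[
\sigma(Q)=b^{-(d-2)k}e^{\beta X_k(z_Q)}c_k/c_0,\qquad O_Q=\exp(\beta\osc_{20Q^*}X_k).
\]
All moments of $O_Q$ are bounded. By \eqref{e.scale},
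\begin{equation}\label{e.nominal}
\Cp(Q)\le O_QV_Q\,\sigma(Q),\qquad\Res(Q)\le O_QV_Q\,\Theta_k/\sigma(Q),
\end{equation}
where $V_Q$ depends only on the fine noise in $2Q^*$, and $\|V_Q\|_p\le C$. Chaining adjacent cubes bounds $\Res(Q_0)$ by $C\max\Res(Q)$, over the $Q\in\cD_1$ in $3Q_0$. Hence
\begin{equation}\label{e.chain}
\Theta_k/c_k\le C\,\Theta_{k+1}/c_{k+1}.
\end{equation}

\begin{lemma}\label{l.cap}
For $1\le k\le N$ we have $\|\Cp(Q_0)\|_{2p}\le Cb^{(\lambda+1)k}c_k/c_0$. In particular $c_0\le Cb^{(\lambda+1)k}c_k$.
\end{lemma}

\begin{proof}
For $1\le i\le n_0$, let $T_i$ be the sum of $\Cp(Q)$ over the $Q\in\cD_k$ meeting the sphere of radius $\sqrt d+4i$ about $z_{Q_0}$. Take the function equal to $1$ inside this sphere and to the maximum of these $\psi_Q$ outside it. It shows that $\Cp(Q_0)\le T_i$.

Put $s=\alpha/\beta\le1$. The $T_i$ are independent and $2p/n_0\le s$, so $\|\min_iT_i\|_{2p}\le\max_i\|T_i\|_s$. By \eqref{e.nominal} and Girsanov's formula,
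\[
\E T_i^s\le\sum_Q\E\Cp(Q)^s\le Cb^{k(d-1-(d-2)s+s^2\beta^2/2)}(c_k/c_0)^s.
\]
The exponent of $b$ equals $ks(\lambda+1)$, for either value of $\alpha$.
\end{proof}

\begin{lemma}\label{l.poincare}
Let $m=m_{Q_1}$ for some $Q_1\in\cD_1$ in $3Q_0$.
\begin{enumerate}
\item[(a)] $\|m(Q)/\sigma(Q)\|_{2p}\le Cb^{-0.9k}$ for $Q\in\cD_k$ and $1\le k\le N$.
\item[(b)] $\int|u-m_{Q_0}u|^2\,dm\le V\bT\,\cE(u;Q_0^*)$ for all $u$, where $\|V\|_p\le C$.
\item[(c)] The variables $(\Res(Q_0)/\bT)^p$ are uniformly integrable as $\eps\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_i\in\cD_i$ be the ancestors of $Q\subset Q_1$, and let $Y_i=X_i-X_{i-1}$. Then $m(Q)e^{-\beta X_k(z_Q)}$ is the product of $e^{-\beta Y_1(z_Q)}$ and the independent factors
\[
e^{\beta(Y_i(z_{Q_i})-Y_i(z_Q))}/Z_{Q_{i-1}},\qquad2\le i\le k .
\]
The variance of each exponent is bounded independently of $b$. By Lemma~\ref{l.partition}, each factor has $L^{2p}$ norm at most $b^{-d-\lambda+0.1}$ when $b$ is large. Together with Lemma~\ref{l.cap} this gives (a).

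Let $T_k$ be the maximum of $m(Q)\Res(Q')/\bT$ over $Q,Q'\in\cD_k$ with $Q'\subset10Q^*$. By (a), \eqref{e.nominal} and a union bound, $\|T_k\|_p\le Cb^{-0.8k}$. The averages of $u$ over successive generations form a martingale under $m$. Its $k$th increment has squared $L^2(m)$ norm at most $CT_k\bT\cE(u;Q_0^*)$. The classical Poincar\'e inequality in generation $N$ bounds the remainder in the same way. Summing gives (b).

For (c), fix $k$, and let $Q^\sharp$ maximize $V_Q$ among the cubes of $\cD_k$ in $5Q_0$. Call a cube far if its center is more than $40Rb^{-k}$ from that of $Q^\sharp$. The maximum of $V_Q$ over far cubes is at most a finite sum of minima of two independent variables. So its $L^{2p}$ norm is at most $C_k$.

Since $d\ge2$, any two far cubes are joined by a chain of far cubes. There are boundedly many other cubes, and each is joined to a far one by a chain of bounded length. Thus $\Res(Q_0)/\bT\le CT_k+V'$ with $\|V'\|_{2p}\le C_k$. As $k$ is arbitrary, (c) follows.
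\end{proof}

For $Q\in\cD_k$ let $\overline\Cp(Q)$ be the largest $\Cp(Q')$ with $Q'\in\cD_k\cup\cD_{k+1}$ and $Q'\subset Q^*$. For $Q,Q'\in\cD_k$ at distance $O(b^{-k})$,
\begin{equation}\label{e.product}
\|\overline\Cp(Q)\Res(Q')\|_{p/3}\le C\bT .
\end{equation}
For $k<N$ this follows from \eqref{e.nominal} and \eqref{e.chain}. For $k\ge N$ it follows from the bound on the local oscillation of $\log a$.

\begin{lemma}\label{l.blend}
Let $A=\{t<|y-x|<t+1000Rb^{-k}\}$, and let $\mathcal A_j$ be the set of $Q\in\cD_j$ with $2Q^*\subset A$. For $u\in H^1(A)$ and $c\in\R$ there is $\hat u\in H^1(A)$, equal to $c$ near the inner boundary and to $u$ near the outer one, such that
\[
\cE(\hat u;A)\le C\Lambda\,\cE(u;A)+C\sum_{Q\in\mathcal A_k}\overline\Cp(Q)|m_Qu-c|^2,
\]
where $\Lambda=1+\sum_{j\ge k}b^{k-j}\max_{Q\in\mathcal A_j}\overline\Cp(Q)\Res(Q)$.
\end{lemma}

\begin{proof}
Let $D=B_{t'}(x)$ with $t'\in t+[500R,501R]b^{-k}$. Consider the maximal cubes $Q\in\cD_j$, $j\ge k$, with $\operatorname{dist}(Q,D^c)\ge100Rb^{-j}$. They cover $D$. The supports of their $\psi_Q$ have bounded overlap, and two supports can meet only if the generations differ by at most one.

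Put $v_Q=c$ in generation $k$ and $v_Q=m_Qu$ otherwise. Let $\hat u=\sum v_Q\psi_Q/\sum\psi_Q$ in $D$, and $\hat u=u$ outside $D$. The traces match as in the classical Whitney construction, because $a$ is smooth and small cubes carry Lebesgue averages. Since $\sum\psi_Q\ge1$, the energy in $D$ is at most $C\sum_Q\Cp(Q)\max_{Q'}|v_Q-v_{Q'}|^2$, where the maximum is over overlapping supports.

Bound these differences by chains of bounded length in the coarser of the two generations. Apart from the terms involving $c$, generation $j$ contributes at most $C\max_{\mathcal A_j}(\overline\Cp\,\Res)$ times the energy of $u$ in the part of $A$ within $Cb^{-j}$ of $\partial D$. On average over $t'$, that energy is at most $Cb^{k-j}\cE(u;A)$.
\end{proof}

Write $r=r_k$. Let $\Fill(x,k)\ge1$ be the least constant with the following property. For every $u\in H^1(A(x,k))$ and every $Q\in\cD_k$ in $\{2r<|y-x|<8r\}$, there is a \emph{filling} $\hat u$, equal to $m_Qu$ on $B_{3r}(x)$ and to $u$ outside $B_{4r}(x)$, with
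\[
\cE(\hat u;A(x,k))\le\Fill(x,k)\,\cE(u;A(x,k)).
\]
Let $\Fill^\circ(x,k)$ be the same constant for the coefficient $a^{(k)}$. Lemma~\ref{l.blend}, chaining around the annulus, \eqref{e.product} and a union bound give
\begin{equation}\label{e.fill}
\|\Fill^\circ(x,k)\|_{p/3}\le C\bT,\qquad1\le k\le N .
\end{equation}

\begin{lemma}\label{l.decay}
Let $K\le N$, and let $D$ be a ball of radius $\ell\ge1$. Outside an event of probability $C\ell^db^{-K}$, the following holds for all $x\in D\cap b^{-K}\Z^d$ and all finite measures $\mu$. If
\begin{equation}\label{e.hole}
\mu(B_{r_k}(x))\le C\Fill(x,k)\,\mu(A(x,k))\quad\text{for }K/2\le k\le K,
\end{equation}
then $\mu(B_{r_K}(x))\le e^{-cK/\bT}\mu(\R^d)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.scales} and \eqref{e.fill}, we have $\Fill(x,k)\le C\bT$ for at least $K/4$ of these $k$. For each of them, $\mu(B_{r_k}(x))\le(1-c/\bT)\mu(B_{9r_k}(x))$.
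\end{proof}

\subsection{Boundedness of the contrast}

\begin{proposition}\label{p.contrast}
We have $\sup_\eps\Theta(\eps)<\infty$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence $\eps\to0$ along which $\Theta_0\ge\bT/2\to\infty$. We show that $\Res(Q_0)/\bT\to0$ in probability along this sequence, which contradicts Lemma~\ref{l.poincare}(c). Steps 2 and 3 give an upper bound for an auxiliary functional. Steps 4 to 7 give a lower bound, and Step 8 compares the two.

\smallskip\noindent\emph{Step 1. Scales and typical events.}
By \eqref{e.chain}, $c_k/c_0\le C^k\Theta_k/\Theta_0\le2C^k$. Lemma~\ref{l.cap} with $k=1$ and the Paley--Zygmund inequality therefore give
\begin{equation}\label{e.pz}
\P(\Cp(Q_0)\ge1/2)\ge p_0>0 .
\end{equation}
Fix large integers $L\ll L'\ll J$, chosen in this order. Put
\[
W=\log\bT,\qquad h=\lceil2J^{-1}\log_bW\rceil,\qquad H=b^h,\qquad K=Jh .
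\]
Then $H\to\infty$ and $H^J\asymp W^2$. By \eqref{e.chain} and Lemma~\ref{l.cap} we have $W\le CN$, so $K\le N$.

\emph{Constants $C$ in exponents of $H$ do not depend on $L,L',J$.} Other constants may depend on them, and are $H^{o(1)}$. An event is \emph{likely} if its probability tends to one.

The cubes of $\cS_j=\cD_{jh}$ are the \emph{blocks of level} $j$. Let $S_j(x)$ be the one containing $x$, and $\hat S$ the parent block of $S$. For $S\in\cS_j$ put $\Delta(S)=(X_{jh}-X_{(j-1)h})(z_S)$, which has variance $\log H$.

Union bounds show that it is likely that, throughout $30Q_0^*$, for $j\le J$ and $(j-1)h\le k,k'\le jh$,
\begin{equation}\label{e.G}
\begin{gathered}
|X_{jh}|\le Cj\log H,\qquad\beta|X_k-X_{k'}|\le(C+j/100)\log H,\\
b^{-k}|\nabla X_k|\le(\log H)^{2/3}.
\end{gathered}
\end{equation}
It is also likely that $V_Q\le Hb^{k/100}$ for all $Q\in\cD_k$ in $Q_0^*$ with $k\le K$. On these events, \eqref{e.nominal} and \eqref{e.chain} give
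\begin{equation}\label{e.block}
\begin{gathered}
\Cp(S)\le H^{C+j/10}\sigma(S)\qquad(S\in\cS_j),\\
\sum_{S\in\cS_j,\ S\subset D}\sigma(S)|m_Su-m_{\hat S}u|^2\le H^{C+j/10}\,\bT\,\cE(u;D').
\end{gathered}
\end{equation}
Here $D\subset5Q_0$ is arbitrary and $D'$ is its $20RH^{1-j}$-neighborhood. The second bound is obtained by chaining through the generations between $\hat S$ and $S$.

\smallskip\noindent\emph{Step 2. An auxiliary functional.}
From now on, coarse and fine refer to generation $K$, and $\omega$ denotes the fine noise. Put
\[
\cE^\circ(g)=b^{(d-2)K}c_K^{-1}\int a^{(K)}|\nabla g|^2,\qquad\kappa(S)=H^{-j}\min\{\sigma(S),1\}\quad(S\in\cS_j).
\]
Let $v=(v_S)$ be indexed by the blocks of level $L'$ in $5Q_0$. Let $|z|\le H^{-J}$ and $\bT^{1/3}\le\tau\le\bT^{2/3}$. Define $F_{z,\tau}(v)$ as the minimum of
\[
\sum_{j=L'+1}^J\sum_{S\in\cS_j}\kappa(S)|v_S-v_{\hat S}|^2+\sum_{S\in\cS_J}\big(\kappa(S)t_S^2+H^{-J}\sigma(S)\cE^\circ(g_S)\big)+\tau\cE^\circ(g),
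\]
where the sums run over blocks in $5Q_0$. The minimum is over the values $v_S$ at levels greater than $L'$, numbers $t_S\ge0$, and functions $g\in H^1(B_{9R}(z_{Q_0}+z))$ and $g_S\in H_0^1(B_{4r_K}(z_S+z))$, subject to
\begin{equation}\label{e.constraint}
|g-v_S|\le t_S+g_S\quad\text{on }B_{3r_K}(z_S+z)\supset S,\qquad S\in\cS_J .
\end{equation}
Let $F(v)$ be the average of $F_{z,\tau}(v)$ with $z$ and $\log\tau$ uniformly distributed. Then $\sqrt F$ is a seminorm.

Call $u$ \emph{normalized} if $m_{Q_0}u=0$ and $\bT\cE(u;Q_0^*)\le1$. We claim it is likely that, for all normalized $u$, the vector $v_S=m_Su$ satisfies
\begin{equation}\label{e.upper}
\|v\|_\infty\le H^{CL'},\qquad F(v)\le H^{C-0.9L'} .
\end{equation}
The first bound follows from \eqref{e.block}. For the second, take $v_S=m_Su$ at all levels, and $g=u$. Take $g_S=|u-\hat u|$ and $t_S=|m_Qu-m_Su|$, where $\hat u$ is a filling in $A(z_S+z,K)$ with inner value $m_Qu$.

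By \eqref{e.block}, level $j$ contributes at most $H^{C-0.9j}$. By \eqref{e.fill}, it is likely that the average of $\Fill^\circ(z_S+z,K)$ over $z$ is at most $H^{1+J/20}\bT$ for all $S$. So the second sum contributes at most $H^{C-0.9J}$. The last term is at most $H^{CJ}\bT^{-1/3}$, which is negligible.

\smallskip\noindent\emph{Step 3. Concentration in the fine noise.}
Fix coarse noise satisfying \eqref{e.G}. We claim it is likely that
\begin{equation}\label{e.conc}
|F(v)-\E_\omega F(v)|\le H^{CL'-J/8}\|v\|_\infty^2\quad\text{for all }v .
\end{equation}
Rescale space by $H^J$, so that $a^{(K)}$ becomes a copy of $a_{b^K\eps}$. First fix $v$ with $\|v\|_\infty\le1$. Setting all free variables to zero gives $F_{z,\tau}(v)\le F_*:=H^{CL'}$. The differential of $F(v)$ with respect to $\log a^{(K)}$ is the average $\mu$ of the measures
\[
\mu_{z,\tau}=\tau\Gamma^\circ(g)+\sum_SH^{-J}\sigma(S)\Gamma^\circ(g_S)
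\]
formed from minimizers, where $\Gamma^\circ$ denotes the energy measure of $\cE^\circ$. We record three properties of $\mu$.

First, $\tau\cE^\circ(g)=\tau\partial_\tau F_{z,\tau}$ for almost every $\tau$, so its average is at most $3F_*/W$. By truncation we may assume $|g|,|v_S|\le1$. Comparison with $t_S=2$, $g_S=0$ then bounds the mass of each term of the sum by $4H^{-J}$. Hence
\[
\int\mu(B_1(x))\,\mu(dx)\le CF_*^2W^{-2}.
\]

Second, by stationarity $\E_\omega\mu_{z,\tau}$ is a translate of $\E_\omega\mu_{0,\tau}$. So $\E_\omega\mu$ has mass at most $F_*$ and density at most $CF_*$.

Third, suppose $B_{9r_k}(x)$ meets none of the spheres bounding the balls in the definition of $F_{z,\tau}$. Replace $g$, and the boundedly many $g_S$ whose domains contain $x$, by fillings. Where \eqref{e.constraint} is imposed, restore it by passing to $\max\{\hat g_S,|\hat g-v_S|-t_S\}$. The new functions are constant on $B_{3r_k}(x)$, and $H^{-J}\sigma(S)\le\tau$. So minimality gives the inequality in \eqref{e.hole} for $\mu_{z,\tau}$. The excluded $z$ form a fraction $O(b^{-k})$. By Lemma~\ref{l.decay},
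\[
\E_\omega\sup_x\mu(B_{b^{-k}}(x))\le H^{CJ}e^{-ck/\bT},\qquad k\le N-K .
\]

Now apply Lemma~\ref{l.var} to $\phi(F)$, where $\phi$ is $1$-Lipschitz and $F=F(v)$. The three properties give
\[
\mathsf A_t\le\mathsf A:=CF_*^2\big(W^{-2}\E_\omega\phi'(F)^2+e^{-W}\big),\qquad\mathsf B_t\le CF_*^2e^{-dt},
\]
and $\mathsf A_t\le H^{CJ}e^{-ct/\bT}$. For $t\ge W$ we have $\mathsf B_t\le\mathsf Ae^{-t}$, so the integrand in \eqref{e.tal} is at most $\mathsf A/t$. Split the integral at $W$ and at $\bT^2=e^{2W}$. The first two parts are $O(W\mathsf A)$, and the last is negligible. Thus
\[
\Var_\omega\phi(F)\le\varsigma^2\big(\E_\omega\phi'(F)^2+e^{-W/2}\big),\qquad\varsigma^2=CF_*^2/W .
\]
We iterate this as in \cite{GrM}. Taking $\phi(x)=\min\{(x-t)_+,4\varsigma\}$ with $t$ above the median gives
\[
\P_\omega(F\ge t+4\varsigma)\le\tfrac18\big(\P_\omega(F\ge t)+e^{-W/2}\big).
\]
The lower tail is handled in the same way. After $W^{1/4}$ iterations we obtain $|F-\E_\omega F|\le CF_*W^{-1/4}$, outside an event of probability $Ce^{-W^{1/4}}$.

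The unit ball of vectors $v$ has a $W^{-1}$-net with $\exp(CH^{dL'}\log W)$ elements. Since $W^{1/4}\asymp H^{J/8}$ and $J\gg L'$, a union bound proves \eqref{e.conc}.

\smallskip\noindent\emph{Step 4. A marked streamline.}
Combine $\omega$ with an independent copy $\tilde X$ of the coarse noise, and mark the resulting objects by tildes. Put $\psi=\tilde\psi_{Q_0}$, and let $\tilde\mu$ be its normalized energy measure. The field $\mathbf j=-\tilde a\nabla\psi/\int\tilde a|\nabla\psi|^2$ is a smooth divergence-free unit flux across an annulus.

Let $\ell$ be its streamline from a point of the inner sphere, chosen according to the flux. The flow preserves volume, so $\ell$ almost surely reaches the outer sphere. By Poincar\'e recurrence and the monotonicity of $\psi$, such lines cover almost all of $\{\mathbf j\ne0\}$. Hence $\E[\int_\ell f\,|\,\tilde X,\omega]=\int f|\mathbf j|$, and by Cauchy--Schwarz
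\begin{equation}\label{e.line}
\E\Big[\int_{\ell\cap D}|\nabla g|\,\Big|\,\tilde X,\omega\Big]\le\big(2\tilde\mu(D)\,\tilde\cE(g;D)\big)^{1/2}\quad\text{if }\widetilde\Cp(Q_0)\ge\tfrac12 .
\end{equation}

Choose $\zeta\in\ell$ so that $\psi(\zeta)$ is uniform. Given $(\tilde X,\omega)$, its law is $\tilde\mu$. Let $\vartheta$ be its law given $\omega$ alone. Given $(\zeta,\omega)$, the law of $\tilde X$ has density $\Xi=(d\tilde\mu/d\vartheta)(\zeta)$ with respect to its unconditional law. Lemma~\ref{l.info} gives $\E\log^+\Xi\le1+\frac12\beta^2J\log H$. We can therefore fix an integer $n$ such that $\P(\Xi>H^{n/4})\le p_0/2$.

\smallskip\noindent\emph{Step 5. Two points on the streamline.}
Fix blocks $Q,Q'\in\cS_L$ in $3Q_0$ with $\varrho=|z_Q-z_{Q'}|\ge100dH^{-L}$. All estimates will be uniform in this pair.

Put $\delta=1/(4J)$ and $s_*=\sqrt{2(d-1+\delta)}\log H$. For $S\in\cS_{j-1}$, consider the spheres about $z_S$ with radii $iH^{-j}$, where $dH\le i\le MH$. Call such a sphere \emph{clean} if $\tilde\Delta\le s_*$ on every block of level $j$ that it meets.

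A sphere fails to be clean with probability $O(H^{-\delta})$. So among $H$ consecutive spheres, more than half fail with probability $O(H^{-\delta})$. There are $M/10$ such groups whose events are independent. If the constant $M$ is large in terms of $J$, it is therefore likely that every block in $Q_0^*$ of level less than $J$ has at least $H/2$ clean spheres.

Take the spheres about $\zeta$ with radii $(1+i/n)H^{-L}$ and $\varrho+(1+i/n)H^{-L}$, where $1\le i\le n$. We call these the \emph{near} and the \emph{far} family. For each of the $2n$ spheres we construct a random point $x\in\ell$, starting from a point $x_{L+1}$ where $\ell$ meets the sphere.

Given $x_{j-1}$, choose a clean sphere of $S_{j-1}(x_{j-1})$ uniformly, and let $x_j$ be a point of $\ell$ on it. This is possible because $\ell$ is connected and has diameter at least $R/2$. Put $x=x_J$. (If the likely event above fails, put $x=x_{L+1}$.) Then $|x-x_j|=O(H^{-j})$. So, given the earlier choices, the block $S_j(x)$ determines each radius chosen up to level $j$, up to $O(1)$ possibilities. On the likely event, this gives
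\begin{equation}\label{e.spread}
\P(x\in S\,|\,\tilde X,\omega,\ell,\zeta)\le H^{CL-j},\qquad S\in\cS_j .
\end{equation}

The \emph{profile} of $S\in\cS_j$ is the sequence $s_i=\lfloor\tilde\Delta(S_i)_+\rfloor$, $L+2\le i\le j$, formed from its ancestors $S_i$. A sequence is \emph{allowed} if $0\le s_i\le s_*+(\log H)^{3/4}$. There are $H^{o(1)}$ allowed sequences, and by \eqref{e.G} it is likely that the profile of $S_J(x)$ is allowed. For an allowed $s$ define
\begin{gather*}
\pi_j=\prod_{i=L+2}^j\P(\Delta\ge s_i),\qquad\sigma_j=H^{-(d-2)j}e^{\beta(s_{L+2}+\dots+s_j)}\frac{c_{jh}}{c_0},\\
\kappa_j=H^{-j}\min\{\sigma_j,1\}.
\end{gather*}
Here $\Delta$ is centered Gaussian with variance $\log H$. We set $\pi_j=1$ for $j\le L+1$, and $\pi_{J+1}=\pi_J$. A given block of level $j$ has profile $s$ with probability at most $2^J\pi_j$, and
\begin{equation}\label{e.entropy}
\pi_j/\pi_{j-1}\ge H^{-(d-1+\delta)-o(1)} .
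\end{equation}

We need two further properties of these points. Let $\tilde\nu$ be the law of $x$ given $(\tilde X,\omega)$. If $\ell$ meets $S$, then $\int_\ell|\nabla\tilde\psi_S|\ge1$. On the likely events and on $\{\widetilde\Cp(Q_0)\ge1/2\}$, the bounds \eqref{e.block}, \eqref{e.line} and \eqref{e.spread} therefore give $\sum_{S\in\cS_j}\tilde\nu(S)^2/\tilde\sigma(S)\le H^{CL-1.9j}$. By Markov's inequality and \eqref{e.spread}, with conditional probability $1-o(1)$,
\begin{equation}\label{e.load}
\tilde\nu(S_j(x))\le H^{CL}\kappa_j,\qquad L+2\le j\le J,
\end{equation}
where $\kappa_j$ is formed from the profile of $S_J(x)$.

Next let $\hat\nu$ be the law of $x$ given $(\zeta,\omega)$. Call the initial sphere \emph{heavy} if some block $S\in\cS_j$, $L+2\le j\le J$, has an allowed profile for which $\hat\nu(S)>H\pi_j$. For given $j$ and $s$, at most $1/(H\pi_j)$ blocks satisfy this inequality.

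Fix $(\zeta,\omega)$, and give $\tilde X$ its unconditional law. Then each sphere is heavy with probability at most $H^{-1/2}$. These events are independent, since they involve only the noise within $O(H^{-L-1})$ of the respective spheres. Under the true law, the probability that $\Xi\le H^{n/4}$ and a whole family is heavy is therefore at most $2H^{n/4-n/2}$.

By \eqref{e.pz} and the pigeonhole principle, there are a near sphere, a far sphere, allowed sequences $s,s'$, and an event $G$ of probability $H^{-o(1)}$, on which the following hold.
\begin{itemize}
\item The likely events of Steps 1 and 5 occur for $(\tilde X,\omega)$, and $\widetilde\Cp(Q_0)\ge1/2$.
\item Neither sphere is heavy.
\item Their points $x,y$ have profiles $s,s'$ and satisfy \eqref{e.load}.
\end{itemize}
Define
\[
\nu_\zeta=\P(G,\,x\in\cdot\,|\,\zeta,\omega),\qquad\bar\nu=\int\nu_\zeta\,\vartheta(d\zeta).
\]
These measures do not depend on any coarse noise. For $S\in\cS_i$ and $L+2\le j\le i$,
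\begin{equation}\label{e.P12}
\nu_\zeta(S)\le H\pi_i,\qquad\bar\nu(S)\le H^{CL}\pi_i\kappa_j .
\end{equation}
The first bound holds because the sphere is not heavy. The second follows by averaging \eqref{e.load} over $\tilde X$, since $S$ must have profile $s$.

For $S\in\cS_J$ and $g_S$ supported in $S^\sharp=B_{5r_K}(z_S)$, combine \eqref{e.spread}, \eqref{e.line} and Cauchy--Schwarz in $\tilde X$ to get
\begin{equation}\label{e.P3}
\E\Big[\one_G\one_{x\in S}\int_\ell|\nabla g_S|\,\Big|\,\omega\Big]\le H^{CL-J}\big(\pi_J\,\vartheta(S^\sharp)\,\sigma_J\,\cE^\circ(g_S)\big)^{1/2}.
\end{equation}
Primed symbols denote the corresponding objects for $y$ and $s'$. They obey the same bounds.

\smallskip\noindent\emph{Step 6. Weights built from the original field.}
Summing \eqref{e.P12} over all blocks of level $j$ gives $H^{-dj}/\pi_j\le H^{CL-j}\sigma_j$. So the numbers
\[
\mathsf D_j=H^{-(d-1/2)j}/(\pi_j\sigma_j),\qquad L+1\le j\le J,
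\]
satisfy $\mathsf D_j\le H^{CL-j/2}$, while $\mathsf D_{L+1}\ge H^{-CL}$. Their maximum is attained at some $j_1\le CL$.

Replace $s_j$ by $\lfloor\alpha\log H\rfloor$ for $L+2\le j\le j_1$. For these $j$, Lemma~\ref{l.cap} gives $\mathsf D_j/\mathsf D_{j-1}\le H^{-1/2+o(1)}$. Hence the new sequence has $\mathsf D_j\le\mathsf D_{L+1}$ for all $j$, which implies
\begin{equation}\label{e.tempered}
H^{-d(j-L)}/\pi_j\le H^{-(j-L)/2}\sigma_j/\sigma_{L+1}.
\end{equation}
We use the new sequence from now on, and treat $s'$ in the same way. It is still allowed. The numbers $\pi_j,\sigma_j,\kappa_j$ have changed by factors of at most $H^{CL}$. So \eqref{e.P12} and \eqref{e.P3} persist, with $H^{CL}\pi_i$ as the first bound.

Using the \emph{original} coarse noise, define
\[
w(x)=\pi_J^{-1}\one\{\Delta(S_j(x))\ge s_j\text{ for }L+2\le j\le J\},
\]
and define $w'$ likewise. Then $\E w=1$. If $i\le J$ is the largest index with $|x-\bar x|\le CH^{-i}$, independence of the finer layers gives
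\begin{equation}\label{e.twopoint}
\E[w(x)w(\bar x)]\le1/\pi_{i+1}.
\end{equation}
Weights at distance greater than $CH^{-L-1}$ are independent. From \eqref{e.P12} and \eqref{e.twopoint} we obtain, with expectations over the weights only,
\begin{equation}\label{e.second}
\E\,\nu_\zeta(w)^2\le H^{CL},\qquad\E\sum_{S\in\cS_j}\bar\nu(w\one_S)^2\le H^{CL}\kappa_j .
\end{equation}

\smallskip\noindent\emph{Step 7. A lower bound for $F$.}
Let $T$ be a uniform rotation about $z_{Q_0}$, followed by a uniform translation in $B_{2R}$. Carry out Steps 4 and 5 for the noise $\omega\circ T$, and push everything forward by $T$. We keep the notation. The bounds \eqref{e.P12}, \eqref{e.P3} and \eqref{e.second} persist, because a block meets boundedly many moved blocks of the same level.

Let $\Omega=\{(x,y):x\in Q,\ |y-x-z_{Q'}+z_Q|\le10H^{-L}\}$, and write
\[
\E_{\omega,T}\Big[\one_\Omega\int\nu_\zeta\otimes\nu_\zeta'\,\vartheta(d\zeta)\Big]=\mathcal Z\,\varpi,
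\]
where $\varpi$ is a probability measure. Before restriction to $\Omega$, the expected mass is $\E[\P(G\,|\,\zeta,\omega)^2]\ge H^{-o(1)}$, and the pairs satisfy $\big||x-y|-\varrho\big|\le5H^{-L}$. Since $\omega\circ T$ is independent of $T$, it follows that $\mathcal Z\ge H^{-CL}$. It also follows that under $\varpi$ the point $x$ is uniform in $Q$ and independent of $y-x$. The law of $y-x$ is a mixture of uniform measures on spherical caps of size comparable to $H^{-L}$.

Define
\[
\Pi=\mathcal Z^{-1}\one_\Omega\int(w\nu_\zeta)\otimes(w'\nu'_\zeta)\,\one\{\nu_\zeta(w)\vee\nu'_\zeta(w')\le H^{C_1L}\}\,\vartheta(d\zeta).
\]
Then
\[
\overline\Pi:=\E_{\omega,T}\Pi\le\Pi^*:=w(x)w'(y)\,\varpi(dx\,dy).
\]
The variables $\nu_\zeta(w)$ and $\nu'_\zeta(w')$ depend on independent weights. By \eqref{e.second}, we can fix $C_1$ so that $\Pi^*-\overline\Pi$ has expected mass at most $H^{-1}$.

Take any $v$, and any competitor for $F_{z,\tau}(v)$, with cost $\mathsf F$. Write $v(x)=v_{S_{L'}(x)}$. Sobolev functions are absolutely continuous along almost every $\ell$. So \eqref{e.constraint} gives, for $x\in\ell\cap5Q_0$ and $S=S_J(x)$,
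\[
|v(x)-g(\zeta)|\le\sum_{j>L'}|v_{S_j(x)}-v_{S_{j-1}(x)}|+t_S+\int_\ell|\nabla g_S|+\int_\ell|\nabla g| .
\]
Multiply by $\one_Gw(x)$, and average over $\tilde X,\ell,\zeta,x$. On the event \eqref{e.G}, blocks meeting $\{w>0\}$ have $\sigma(S)\ge H^{-CL}\sigma_j$. By Cauchy--Schwarz, the terms on the right contribute as follows.
\begin{itemize}
\item The first two give at most $H^{CL}\mathsf F^{1/2}\big(\sum_{j>L'}\sum_{S\in\cS_j}\bar\nu(w\one_S)^2/\kappa_j\big)^{1/2}$.
\item By \eqref{e.P3}, the third gives at most $H^{CL}\mathsf F^{1/2}\big(\sum_{S\in\cS_J}w(z_S)\vartheta(2S^\sharp)\big)^{1/2}$.
\item By \eqref{e.line}, the fourth gives at most $H^{CJ}(\mathsf F/\tau)^{1/2}\le\mathsf F^{1/2}$.
\end{itemize}
The same holds for $y$, \emph{with the same value} $g(\zeta)$. The triangle inequality and the truncation in $\Pi$ therefore yield
\[
\int|v(x)-v(y)|\,d\Pi\le\big(\mathsf N\,F_{z,\tau}(v)\big)^{1/2}.
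\]
Here $\mathsf N$ depends only on $w,w',\omega,T$, and $\E\mathsf N\le H^{CL}$ by \eqref{e.second}. Average over $z,\tau,\omega,T$ with $v$ fixed. If $\E_{\omega,T}\mathsf N\le H^{CL}$, which is likely, then on the event \eqref{e.G}
\begin{equation}\label{e.lower}
\int|v(x)-v(y)|\,d\overline\Pi\le H^{CL}\big(\E_\omega F(v)\big)^{1/2}\quad\text{for all }v .
\end{equation}

\smallskip\noindent\emph{Step 8. Concluding the proof.}
Two independent samples from $\varpi$ satisfy $|x-\bar x|\le CH^{-i}$ and $|y-\bar y|\le CH^{-i'}$ with probability at most
\[
CH^{-d(i\vee i'-L)-(d-1)(i\wedge i'-L)},\qquad i,i'\ge L .
\]
The mass of $\Pi^*$ has mean one, and only terms with $i\vee i'>L$ contribute to its variance. By \eqref{e.entropy} and \eqref{e.twopoint}, the variance is at most $H^{-1+2\delta J+o(1)}\to0$. The same computation shows that the first marginal satisfies $\E\sum_{S\in\cS_j}\Pi_1^*(S)^2\le H^{C-d(j-L)}/\pi_j$ for $j>L$.

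By \eqref{e.tempered}, it is therefore likely that $\overline\Pi$ has mass at least $1/2$, that
\begin{equation}\label{e.marginal}
\sum_{S\in\cS_j}\Pi_1^*(S)^2\le H^{C-(j-L)/2}\sigma_j/\sigma_{L+1},\qquad L<j\le L',
\end{equation}
and that the second marginal obeys the analogous bound. Call the pair $(Q,Q')$ \emph{linked} if these bounds and the bound on $\E_{\omega,T}\mathsf N$ hold. This event depends only on $w,w'$. So it is independent of the coarse noise of generation $Lh$.

Work on the likely events of Steps 1 to 3, which do not depend on the pair. Let $u$ be normalized and let $v_S=m_Su$. For a linked pair, \eqref{e.upper}, \eqref{e.conc} and \eqref{e.lower} give
\[
\int|v(x)-v(y)|\,d\overline\Pi\le H^{CL}\big(H^{C-0.9L'}+H^{CL'-J/8}\big)^{1/2}\le H^{-1}.
\]
By \eqref{e.G} and Lemma~\ref{l.cap}, a block $S\in\cS_j$ charged by $\Pi_1^*$ has
\[
\sigma(S)\ge H^{-C-L/100}\sigma(Q)\,\sigma_j/\sigma_{L+1}.
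\]
Sum the increments from level $L$ to level $L'$, using \eqref{e.block}, \eqref{e.marginal} and Cauchy--Schwarz. We find
\[
\int|v(x)-m_Qu|\,d\Pi^*\le e_Q:=\big(H^{C+L/5}\,\bT\,\cE(u;3Q^*)/\sigma(Q)\big)^{1/2}.
\]
The same holds for $y$ and $Q'$, after a bounded number of additional steps between blocks of level $L$. Hence
\begin{equation}\label{e.link}
|m_Qu-m_{Q'}u|\le2(e_Q+e_{Q'}+H^{-1}).
\end{equation}
For pairs closer than $100dH^{-L}$ this follows directly by chaining, and we count them as linked.

Let $m,m'$ be the measures of two cubes of $\cD_1$ in $3Q_0$. By Lemma~\ref{l.poincare}(a), it is likely that $m(Q)\le H^{-L/2}\sigma(Q)$ for all $Q\in\cS_L$. Then
\[
\sum_Qm(Q)e_Q^2\le H^{C+L/5-L/2}\to0,
\]
because $L$ is large. The same holds for $m'$.

The masses $m(Q),m'(Q')$ depend only on the coarse noise of generation $Lh$. So the $m\otimes m'$-mass of the unlinked pairs tends to zero in probability. By Lemma~\ref{l.poincare}(b) and Cauchy--Schwarz, so does their contribution to $\sum m(Q)m'(Q')|m_Qu-m_{Q'}u|$, uniformly in $u$. With \eqref{e.link}, this shows that $\sup|mu-m'u|\to0$ in probability, the supremum being over normalized $u$. That is, $\Res(Q_0)/\bT\to0$ in probability.
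\end{proof}

\subsection{Proof of Theorem~\ref{t.reg}}
By Proposition~\ref{p.contrast}, $\bT\le C$.

\smallskip\noindent\emph{Step 1. Parts (i) and (iv).}
Chain the averages of $\psi_{Q_0}$ from $Q_0$ to a cube outside its support. This gives $1\le C\Cp(Q_0)\max\Res(Q)$, over boundedly many $Q\in\cD_0$. So $\Theta(\eps)\ge c$. By \eqref{e.chain} and Lemma~\ref{l.cap}, $c_k\asymp c_{k+1}$.

For a condenser, take maxima of the $\psi_Q$ over small cubes in each bounded plate. A linear combination of these functions is admissible, and \eqref{e.nominal} bounds its energy. Chaining averages gives the lower bound in (i).

For (iv), we check \eqref{e.hole} for the energy measure of a potential $u$, when $k$ is large. If no plate meets $B_{4r_k}(x)$, compare $u$ with a filling $\hat u$. Otherwise choose the cube $Q$ inside that plate, whose value is $c$, and compare $u$ with the pointwise median of $u,\hat u,c$. Lemma~\ref{l.decay} then gives (iv).

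\smallskip\noindent\emph{Step 2. Local boundedness.}
Let $\Poi(Q)$ be the best constant in $\int|u-m_Qu|^2dm_Q\le\Poi(Q)\cE(u;Q^*)$. By Lemma~\ref{l.poincare}(b) and scaling, it obeys the same bounds as $\Res(Q)$. So there is a tight $V$ such that, for all $k$ and all $Q\in\cD_k$ meeting $U$,
\[
\Res(Q)+\Poi(Q)\le Vb^{Ck},\qquad\overline\Cp(Q)\big(\Res(Q)+\Poi(Q)\big)\le Vb^{k/10}.
\]
Let $B_{2\varrho}\subset U$, and let $v\ge0$ be a subsolution with $\cE(v;U)\le1$. We claim that there is $k_0=k_0(V,\varrho,M)$ with the following property. If $m_Q\{v>0\}\le1/2$ for all $Q\in\cD_{k_0}$ in $B_{2\varrho}$, then $v\le1$ in $B_\varrho$.

We use a De Giorgi iteration. Put $\varrho_k=\varrho(1+2^{k_0-k})$ and $v_k=(v-1+2^{k_0-k})_+$. Assume that $m_Q\{v_k>0\}\le1/2$ for all $Q\in\cD_k$ in $B_{\varrho_k}$. Then $(m_Qv_k)^2\le2\Poi(Q)\cE(v_k;Q^*)$.

In a concentric shell $A\subset B_{\varrho_k}$ of width $1000Rb^{-k}$, apply Lemma~\ref{l.blend} with $c=0$. Test the subsolution inequality for $v_k$ with $(v_k-\hat v_k)_+$. The energy of $v_k$ in the ball enclosed by $A$ is then at most $CVb^{k/10}\cE(v_k;A)$. Iterating over consecutive shells,
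\[
\cE(v_k;B_{(\varrho_k+\varrho_{k+1})/2})\le\exp(-c\varrho\,2^{-k}b^{0.9k}/V).
\]
If $k_0$ is large, it follows that $m_{Q'}v_k\le2^{-k-2}$ for all $Q'\in\cD_{k+1}$ in $B_{\varrho_{k+1}}$. Markov's inequality gives the hypothesis for $k+1$. For $k\ge N$ the averages are Lebesgue averages, so the claim follows.

\smallskip\noindent\emph{Step 3. The oscillation bounds.}
Suppose that $m_Q\{v=0\}\ge1/2$ for one cube $Q$ of a fixed generation, in a fixed compact part of $U$. Chaining bounds the averages of $v$ over the cubes of $\cD_{k_0}$ near $U'$ by a constant $C(V)$. Apply the claim to $(v-2C(V))_+$. By homogeneity,
\begin{equation}\label{e.sup}
\sup_{U'}v\le V_\eps\,\cE(v;U)^{1/2}.
\end{equation}

If in addition $v\le1$, then $-\log(1-v/(1+\eta))$ is a subsolution with the same zero set. By the logarithmic Caccioppoli inequality and (i), its energy on a compact subset of $U$ is tight, uniformly in $\eta>0$. So \eqref{e.sup} gives $\sup_{U'}v\le1-1/V_\eps$.

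This proves the two displayed inequalities in (ii) for subsolutions. For a solution, apply the two bounds just obtained to $(v-c)_\pm$, where $c$ is a median of $v$ under $m_Q$.

\smallskip\noindent\emph{Step 4. Continuity.}
The best constants in these inequalities depend only on the coefficient in $U$. Apply them to $a^{(k)}$ in subannuli of $A(x,k)$. By Lemma~\ref{l.scales} and the maximum principle, the oscillation of a solution decreases by a fixed factor at most of the scales $k\le K\le N$. This holds simultaneously for all $x\in b^{-K}\Z^d$ in a bounded set, outside an event of probability $Cb^{-K}$. The H\"older bound in (ii) follows.

Near $\partial\Omega$, use the subsolutions $(u_\eps-\sup f)_+$ and $(\inf f-u_\eps)_+$, extended by zero, with the extrema taken over $\partial\Omega\cap B_{9r_k}(x)$. If $B_{7r_k}(x)$ meets $\partial\Omega$, the cone condition shows that they vanish on a ball of radius comparable to $r_k$ in the annulus. We obtain the same decrease, up to the local oscillation of $f$. This proves (iii). \qed

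\appendix
\section{Gaussian estimates}

\begin{lemma}\label{l.partition}
If $b$ is large, then $\|Z_Q^{-1}\|_{4p}\le b^{-d-\lambda+1/20}$.
\end{lemma}

\begin{proof}
By scaling take $Q=Q_0$, and let $I_s=\int_{Q_0}e^{\beta X^s}$. Since $\alpha<\sqrt{2d}$, Kahane's theorem \cite{Ka} says that $\int_{Q_0}e^{\alpha X^s-\alpha^2s/2}$ has an almost surely positive limit. By Girsanov's formula, the contribution of $\{X^s<(\alpha-\eta)s\}$ has mean tending to zero. So $\P(I_s\ge e^{(\lambda-2\beta\eta)s})\ge1/2$ for large $s$.

Apply this to $X^s-X^{\eta s}$ in $ce^{\eta s}$ separated cubes of side $e^{-\eta s}$. Outside an event of probability $2^{-ce^{\eta s}}$, we get $I_s\ge e^{(\lambda-C\eta)s}\inf_{Q_0}e^{\beta X^{\eta s}}$. For $t\ge1$ we have $\|\sup_{Q_0}e^{-\beta X^t}\|_m\le e^{C_mt}$. Use this with $t=\eta s$, and with $t=s$ on the exceptional event. It gives $\|I_s^{-1}\|_{8p}\le e^{-(\lambda-C\eta)s}$.

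Finally, $I_{\log b}\le b^{-d}Z_{Q_0}\max_{Q'}e^{\beta\osc_{Q'}X_1}$. The maximum over the children $Q'$ has $L^{8p}$ norm $b^{o(1)}$. Choose $\eta$ small.
\end{proof}

\begin{lemma}\label{l.var}
Let $G$ be a Lipschitz function of $\log a_\eps$ in the uniform norm on a bounded set. Suppose the total variation of its differential is bounded by a random measure $\mu$. Put $\mathsf A_t=\E\|\varphi_t*\rho_\eps*\mu\|_{L^2}^2$ and $\mathsf B_t=\|\varphi_t*\rho_\eps*\E\mu\|_{L^2}^2$. Then the expected conditional variance of $G$, given the noise with $t\le s$, is at most $\beta^2\int_s^\infty\mathsf A_t\,dt$, and
\begin{equation}\label{e.tal}
\Var G\le C\int_0^\infty\frac{\mathsf A_t\,dt}{1+\log(\mathsf A_t/\mathsf B_t)} .
\end{equation}
The integrand is increasing in both $\mathsf A_t$ and $\mathsf B_t$. Moreover, $\mathsf B_t\le Ce^{-dt}\|\E\mu\|_{L^2}^2$, and
\[
\mathsf A_t\le C\min\{1,e^{-t}/\eps\}^d\ \E\int\mu(B_{e^{-t}\vee\eps}(x))\,\mu(dx).
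\]
\end{lemma}

\begin{proof}
The Malliavin derivative satisfies $|D_{y,t}G|\le\beta(\varphi_t*\rho_\eps*\mu)(y)$. So the first claim is the Gaussian Poincar\'e inequality.

For the Ornstein--Uhlenbeck semigroup $P_s$ we have $\Var G=2\int_0^\infty e^{-2s}\E\|P_sDG\|^2ds$. Hypercontractivity and interpolation give $\|P_sf\|_2\le\|f\|_1^{\theta}\|f\|_2^{1-\theta}$ with $\theta=\tanh s$. By H\"older's inequality in $y$, the scale $t$ contributes at most $2\beta^2\int_0^\infty e^{-2s}\mathsf A_t^{1-\theta}\mathsf B_t^\theta\,ds$. This gives \eqref{e.tal}. The last two bounds follow from Young's inequality and $\|\varphi_t\|_{L^1}^2=Ce^{-dt}$.
\end{proof}

\begin{lemma}\label{l.info}
Fix the fine noise of generation $K$. Let $\mu$ be the normalized energy measure of $\psi_{Q_0}$, and let $\vartheta$ be its average over the coarse noise. Then
\[
\E\int\log\frac{d\mu}{d\vartheta}\,d\mu\le\tfrac12\beta^2K\log b .
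\]
\end{lemma}

\begin{proof}
Let $\mathbf v=\sqrt a\,\nabla\psi_{Q_0}$. Let $\mathsf P$ be the orthogonal projection of $L^2$ onto the fields $\sqrt a\,\nabla\phi$, with $\phi$ in $H_0^1$ of the annulus. If $\log a$ is varied in the direction $f$, the derivative of $\mathbf v$ is $\frac12(1-2\mathsf P)(f\mathbf v)$. Since $1-2\mathsf P$ is an isometry, the derivative of $\mathbf v/\|\mathbf v\|_{L^2}$ has squared norm at most $\frac14\int f^2d\mu$.

Summing over an orthonormal basis of the coarse noise gives at most $\frac14\beta^2K\log b$. Now apply the Gaussian logarithmic Sobolev inequality $\operatorname{Ent}(g^2)\le2\E\|Dg\|^2$ to $g=|\mathbf v(x)|/\|\mathbf v\|_{L^2}$, and integrate in $x$.
\end{proof}

\end{document}
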